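\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Counting fixed point free pseudo-Anosov homeomorphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} On a closed surface of genus $g\ge 9$, the number of conjugacy classes of fixed point free pseudo-Anosov homeomorphisms with dilatation at most $L$ is $L^{6g-9+o(1)}$. In any stratum of dimension $h$, the classes with a bounded number of fixed points number at most $L^{h-2+o(1)}$. This bounds the number of periodic orbits of the Teichm\"uller flow that the Rauzy-Veech induction misses. The exponent $h-2$ is exact in the hyperelliptic components $\mathcal H^{hyp}(2g-2)$ for $g\ge6$.\\

{\em 2020 Mathematics Subject Classification.} {\footnotesize Primary: 37E30. Secondary: 32G15, 37C35, 57K20.}\\
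{\em Key words and phrases.} {\footnotesize Pseudo-Anosov homeomorphisms, fixed points, counting, splitting sequences, Rauzy-Veech induction.}

\section{Introduction}

How many pseudo-Anosov homeomorphisms have no fixed point?

The question comes from the counting of periodic orbits of the Teichm\"uller flow. A loop of the Rauzy-Veech induction always produces a homeomorphism with a fixed point of negative index. Los [Lo] found infinitely many pseudo-Anosov homeomorphisms without such a point in a single stratum of genus 3. He concluded that a more precise counting needs another strategy.

The totals are now known. Conjugacy classes with dilatation at most $L$ number asymptotically $L^h/(h\log L)$. Here $h=6g-6$ for the closed surface of genus $g$ [EM], and $h$ is the complex dimension for a component of a stratum [EMR]; see also [Bu]. The orbits that avoid a large compact set have growth exponent at most $h-1+\epsilon$ [EM], [EMR], and at least $h-1$ [Ha1]. As for fixed points, Aougab, Futer and Taylor [AFT] estimated the logarithm of their number, up to multiplicative and additive constants, by subsurface projections. They also gave infinite fixed point free families on closed surfaces of large genus. Boissy and Lanneau [BL] extended the Rauzy-Veech construction in order to study small dilatations in hyperelliptic components. None of these results gives the growth rate of the fixed point free classes.

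Let $P_g(L,N)$ be the number of conjugacy classes of orientation preserving pseudo-Anosov homeomorphisms of the closed surface of genus $g$ with dilatation at most $L$ and at most $N$ fixed points.

\begin{theorem}\label{main}
For every $g\ge 9$ and every $N\ge0$,
\[
\lim_{L\to\infty}\frac{\log P_g(L,N)}{\log L}=6g-9 .
\]
The upper bound $P_g(L,N)\le L^{6g-9+o(1)}$ holds for all $g\ge3$.
\end{theorem}

The second result concerns strata. In a stratum of Abelian differentials, periodic orbits correspond to homeomorphisms that preserve the orientation of the foliations. All their regular fixed points have index $-1$. So those without fixed points of negative index have at most $2g-2$ fixed points.

\begin{theorem}\label{strata}
(i) In any stratum of Abelian or holomorphic quadratic differentials, of genus $g\ge2$ and complex dimension $h$, the pseudo-Anosov conjugacy classes with at most $N$ fixed points and dilatation at most $L$ number at most $L^{h-2+o(1)}$.

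(ii) In $\mathcal H^{hyp}(2g-2)$ with $g\ge6$, where $h=2g$, the classes without fixed points of negative index number $L^{h-2+o(1)}$.

(iii) In $\mathcal H(1,\dots,1)$ with $g\ge9$, where $h=4g-3$, the classes without any fixed point number at least $L^{h-4-o(1)}$.
\end{theorem}

Thus the proportion of orbits with no fixed point of negative index is at most $L^{-2+o(1)}$, and no better exponent is valid for all strata. By [Ha1], the upper bounds cannot be obtained merely by showing that these orbits leave compact sets.

The examples of [Lo] are obtained by twisting along a curve that is disjoint from its image. The formula of [AFT] shows, conversely, that when there are few fixed points every subsurface with a large projection is disjoint from its image. We prove a train-track version of this fact, and show that the dimension of the displaced sub-tracks governs the growth rate.

Section 2 recalls splitting sequences and their relation to fixed points. Section 3 finds the displaced sub-tracks and bounds their dimension. Section 4 proves the upper bounds. The examples giving the lower bounds are built in section 5.

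\section{Train-track maps and fixed points.}

In sections 2 to 4, $S$ is closed of genus $g\ge2$, and $C$ denotes constants that depend only on $g$ and $N$. Our reference for train-tracks is [PH].

\subsection{Splitting morphisms.}

Train-tracks are trivalent, and their complementary regions are discs with at least three cusps. So they have $n\le 18g-18$ edges. Each vertex has one {\em large} and two {\em small} half-edges. Let $V(\tau)$ be the space of real weights on $\tau$ satisfying the switch conditions. Its dimension is the dimension $h$ of the stratum given by the singularity type and the orientability of $\tau$. A {\em measure} is a non-negative element of $V(\tau)$. The cone of measures embeds in the space of measured laminations. Its extremal rays are spanned by integer measures with weights at most 2.

Split $\tau$ at an edge $b$ that is large at both ends. Two of the four neighbouring half-edges, the {\em winners}, become large. The other two, the {\em losers}, stay small. The new edge inherits the label $b$. The {\em splitting morphism} $\tau'\to\tau$ sends each edge to the edge with the same label, except that the losers are prolonged across $b$. It induces an isomorphism $V(\tau')\to V(\tau)$, bijective on integer points, which adds the weights of the two losers to that of $b$. We identify the two spaces in this way.

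In $\tau'$, the weight of a winner is the weight of $b$ plus that of a loser. If a measure $\xi$ on $\tau'$ is positive on $b$, then its weights on $\tau$ determine the winners. We say that the splitting is {\em directed} by $\xi$.

Splittings at distinct large edges commute. For sequences directed by a given $\xi$, this has the usual consequences:\\
$\bullet$ The final track depends only on the number of times each label is split, and the weight of a label only on the number of times that label is split.\\
$\bullet$ Two sequences have a common continuation, in which each label is split the larger of the two numbers of times.

\subsection{Periodic sequences.}

Let $f$ be pseudo-Anosov with dilatation $\lambda=e^R$ and attracting lamination $x$. Take a track that carries $x$ with positive weights, and repeatedly split the edges of maximal weight. Agol [Ag, Lemma 2.1, Theorem 3.5] proved that every edge is eventually split, and that the sequence is eventually periodic under $f$, with weights divided by $\lambda$ in each period.

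Extend the periodic part to a bi-infinite sequence, and let an edge $b$ be split at time $-\log x(b)$. We obtain tracks $\tau_t$, $t\in\mathbb R$, with weights at most $e^{-t}$ and with $\tau_{t+R}=f(\tau_t)$. Composing $f$ with the morphism $\tau_{t+R}\to\tau_t$ gives a train-track map $F:\tau_t\to\tau_t$.

\begin{lemma}\label{diag}
If $f$ has at most $N$ fixed points, then for every edge $b$ of $\tau_t$ the path $F(b)$ crosses $b$ at most $8gN+1$ times.
\end{lemma}

{\em Proof.} Suppose there are $k\ge2$ crossings, and fix a lift $\tilde b$ to the universal cover. The crossings give $k$ distinct lifts $\tilde F$ with $\tilde F(\tilde b)\supset\tilde b$. Each corresponding lift $\tilde f$ contracts into itself the band of leaves of $x$ running through $\tilde b$. So it preserves one of these leaves, $\Lambda$, and fixes a point on the corresponding leaf of the foliation.

A lift of $f$ has at most one fixed point, and its invariant leaves pass through that point. Up to deck transformations there are therefore at most $(4g-2)N$ pairs $(\tilde f,\Lambda)$.

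Each pair accounts for at most two crossings. Otherwise $\tilde F$, which is a homeomorphism of the line followed by $\Lambda$, would have fixed points in three lifts of $b$ on this line. The segment between the outer two fixed points would be invariant. This is impossible, because $\tilde F$ sends vertices to vertices and sends the middle lift to a path of at least two edges. $\square$

\section{Displaced sub-tracks.}

Fix a small $\epsilon>0$ with $1/\epsilon$ an integer. Let $f$ have at most $N$ fixed points. We show that, most of the time, the splittings take place in sub-tracks that $F$ moves off themselves.

\subsection{Good windows.}

An edge of the sequence is {\em born} when the previous edge with the same label is split, and it {\em dies} when it is split. The lifetimes of the $f$-orbits of edges add up to $nR$. So if $\nu(K)$ is the number of orbits with lifetime at least $K$, then $\int_0^\infty\nu=nR$. Since $\nu$ is non-increasing, one of the numbers $K=36g\cdot2^i$, $0\le i\le 2n/\epsilon^2$, satisfies
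\[
K\nu(K)\le\epsilon^2R .
\]
Choose such a $K$ and put $T=K/\epsilon$. Both are bounded in terms of $\epsilon$ and $g$. Discarding finitely many conjugacy classes, we assume $R\ge2T$.

Cut $[0,R]$ into {\em windows} $[t,t+T]$ and one last shorter window. A full window is {\em good} if no edge of lifetime at least $K$ is born or dies in $[t,t+T+2K]$. The other windows are {\em bad}. Their total length is at most
\begin{equation}\label{bad}
CT\nu(K)+T\le C\epsilon R+T .
\end{equation}

In a good window there are two kinds of labels. A {\em light} label is not split during $[t,t+T+2K]$. A {\em heavy} label is split within time $K$ after any time $s$ of the window. Hence, at time $s$,
\begin{equation}\label{gap}
x(b)\le e^{-t-T-2K}\ \mbox{ if $b$ is light},\qquad
e^{-s-K}\le x(b)\le e^{-s}\ \mbox{ if $b$ is heavy}.
\end{equation}
Winners are always heavy, since they outweigh the new edge.

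\begin{lemma}\label{rec}
At each time $s$ of a good window there is an integer measure $v$ on $\tau_s$ whose support is the set of heavy edges, with weights at most $C$ and with $v\le Ce^{s+K}x$.
\end{lemma}

{\em Proof.} Write $x=\sum c_kv_k$ with at most $n$ extremal integer measures $v_k$ of weights at most 2. Let $v$ be the sum of those $v_k$ with $c_k\ge e^{-s-K}/2n$. Since $e^K>2n$, the inequalities (\ref{gap}) show that $v$ is positive exactly on the heavy edges. $\square$\\

So the heavy edges form a sub-track, which contains the large half-edge at each of its vertices. We call its connected components the {\em components} of the window. Their sets of labels do not change during the window, and a circle remains a circle. We write $W_s$ for the component $W$ at time $s$.

\subsection{The components are displaced.}

The next lemma is an analogue of the positivity of complete Rauzy paths in [MMY].

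\begin{lemma}\label{spread}
A non-zero measure supported on $W_{t+nK}$ is positive on every edge of $W_t$.
\end{lemma}

{\em Proof.} Let $Z_s$ be the set of labels of $W$ on which the measure vanishes at time $s$. It can only shrink when $s$ decreases, and it is never all of $W$. It suffices to show that it cannot be constant and non-empty on an interval of length $K$.

Suppose it is. Since $W$ is connected, at the start of the interval some half-edge $a$ of $Z_s$ is small at a vertex whose large half-edge has positive weight. When that large half-edge is split, the new edge has positive weight, hence so do the winners. Thus $a$ loses, and it is again small at a vertex whose large half-edge has positive weight. So the edge of $a$ is never split in the interval, although it is heavy. $\square$

\begin{proposition}\label{free}
If $\epsilon$ is small enough in terms of $g$ and $N$, then every component $W\subset\tau_{t+T}$ of a good window satisfies $F(W)\cap W=\emptyset$.
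\end{proposition}

{\em Proof.} Call an edge of $\tau_{t+T}$ {\em long} if its image in $\tau_{t+nK}$ contains a path in $W_{t+nK}$ with $(2n+1)(8gN+2)$ edges. A train path with $2n+1$ edges contains a closed train path, which defines a measure. By Lemma \ref{spread}, the image in $\tau_t$ of a long edge crosses every edge of $W_t$ at least $8gN+2$ times.

Let $G$ be the image of $f(W_t)\subset\tau_{t+R}$ in $\tau_{t+T}$. By Lemma \ref{diag}, $G$ contains no long edge.

At each vertex of $W$ the large half-edge is split within time $K$, and one of the small half-edges is then prolonged by a path in $W$. If $W$ were the whole track, some half-edge would be prolonged at least $(1/\epsilon-n)/2n$ times after time $t+nK$. Its edge would be long, while $G$ would be the whole track. So $W$ is a proper sub-track.

A light half-edge attached to $W$ always loses and remains attached to $W$. It is prolonged at least $1/\epsilon-n$ times after time $t+nK$, so its edge is long. Hence the connected graph $G$ is either contained in $W$ or disjoint from it.

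In the first case $F(W_t)\subset W_t$. All iterates of a curve carried by $W_t$ are then carried by $W_t$, and so is their projective limit $x$. This is false, since $x$ is positive on every edge. Therefore $G$, which contains $F(W)$, is disjoint from $W$. $\square$

\subsection{Dimension.}

For a good window, let $U\subset V(\tau_{t+T})$ be the subspace of weights that vanish on the light edges. By Lemma \ref{rec}, it is spanned by measures supported on single components.

\begin{proposition}\label{dim}
We have $\dim U\le h-2$. If $g\ge3$, then also $\dim U\le 6g-9$.
\end{proposition}

{\em Proof.} Write $V=V(\tau_{t+T})$. There is a light edge, so $x\notin U$. Suppose that $U$ has codimension one. Then the weight of any light edge is a linear form whose kernel is exactly $U$. If $\xi$ is a measure on a component $W$, then $f(\xi)$ vanishes on the light edges attached to $W$, by Proposition \ref{free}. Hence $f(U)=U$. Now $U$ is rational and $f$ is an automorphism of the integer lattice of $V$, so $f$ acts on $V/U$ by $\pm1$. This contradicts $f(x)=\lambda x$, and proves the first bound.

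For each component $W$, let $Y$ be a regular neighbourhood of $W$ together with its complementary discs. These essential subsurfaces are disjoint. By Proposition \ref{free}, each $f(Y)$ can be isotoped off $Y$. Let $\Gamma$ be the multicurve formed by their boundary curves, without repetition, and by a pants decomposition of the rest of $S$. Each component of $S-\Gamma$ is a pair of pants or one of the $Y$. The measures in $U$ do not cross $\Gamma$, so
\[
\dim U\le 6g-6-|\Gamma| .
\]
It remains to exclude $|\Gamma|\le2$.

If $S-\Gamma$ has at most two components, one of them has $|\chi|\ge g-1\ge2$, so it is one of the $Y$. The complement of $Y\cup f(Y)$ then consists of annuli. The curves between $Y$ and $f(Y)$ are exactly the boundary curves having $Y$ on one side only, and also those having $f(Y)$ on one side only. They form an invariant multicurve, which is impossible.

Otherwise two separating curves cut $S$ into a chain $Y_1,Y_2,Y_3$, none of which is a pair of pants. We may assume $f(Y_2)\subset Y_1$. Let $c$ be the curve between $Y_1$ and $Y_2$. Then $f(c)$ can be isotoped into $Y_1$, as a boundary curve of $f(Y_2)$. It can also be isotoped off $Y_1$, as the boundary of $f(Y_1)$. So $f(c)=c$, again a contradiction. $\square$

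\section{Counting splitting sequences.}

Let $\delta$ be $6g-9$ for Theorem \ref{main} and $h-2$ for Theorem \ref{strata}. We show that a good window offers about $e^{\delta T}$ choices. The difficulty is that a high power of a Dehn twist spreads over many windows, and its exponent must be counted only once. Twists are also treated separately in [AHT] and [Ha2].

\subsection{Spirals.}

Let $x$ be a positive measure on $\tau$. A {\em spiral} is an embedded closed train path $c$ such that the half-edges attached on its left all point one way along $c$, and those on its right all point the other way. Both sides carry the same total attached weight $w(c)$. The weights of the edges of $c$ differ by at most $w(c)$. The {\em depth} of $c$ is
\[
m(c)=\big\lfloor \min_{b\subset c}x(b)/w(c)\big\rfloor ,
\]
and $c$ is {\em deep} if $m(c)\ge2$. Distinct deep spirals are disjoint. Otherwise each would contain an edge attached to the other, and each minimal weight would be at least twice the other.

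Let $D_c$ be the Dehn twist along $c$ in the direction of the spiral. For $1\le k\le m(c)-2$, the track $D_c^k\tau$ carries $x$, with the weights on $c$ lowered by $kw(c)$. We call the passage from $\tau$ to $D_c^k\tau$ a {\em twist move}. Put
\[
\tau^*=\Big(\prod_{c\ \rm deep}D_c^{m(c)}\Big)\tau,
\qquad
\Phi(\tau)=\sum_{c\ \rm deep}\log m(c).
\]
A twist move does not change $\tau^*$.

Let $H$ be a subgraph of $\tau$ that contains the large half-edge at each of its vertices. An {\em exchange along $H$} is a splitting of an edge of $H$ whose winners are in $H$ and whose losers are not. It swaps two facing half-edges attached to opposite sides of $H$, and leaves $H$ otherwise unchanged.

\begin{lemma}\label{exch}
A sequence of exchanges along $H$ has at most $C$ terms on the components of $H$ that are not circles. If it is directed by $x$, then on each circle it can be reordered into at most one twist move and at most $C$ splittings.
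\end{lemma}

{\em Proof.} On an arc of $H$, two half-edges are swapped at most once, since afterwards they point away from each other.

Consider a circle on which some pair is swapped. If it is not a spiral, there is a third half-edge on the same side as one member of the pair and with the same direction as the other. Neither member can pass it, so the pair is swapped only once.

On a spiral, the cyclic order on each side is preserved. So the numbers of swaps of the various left-right pairs differ by at most 2. Swapping every such pair once is the twist $D_c$. The sequence is therefore $D_c^k$ followed by at most $C$ exchanges. If $k>2$, we take $D_c^{k-2}$ as the twist move. $\square$

\subsection{One window.}

\begin{lemma}\label{window}
(a) Over a time interval of length at most 1, the sequence can be reordered into at most $C$ splittings and twist moves. Each twist move lowers $\Phi$ by at most $C$.

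(b) Over a good window with $r$ circle components, it can be reordered into a {\em main step}, at most $C$ splittings, and at most $r$ twist moves. Each twist move lowers $\Phi$ by at most $T+K+1$. The main step leaves unchanged the spirals of depth greater than $e^K$. Given $\tau_t$, $K$ and $r$, it has at most $e^{(\delta-r)T+CK}$ possible results.
\end{lemma}

{\em Proof.} (a) Let the interval start at $t$, and let $H$ consist of the edges of weight at least $e^{-t}/10$. A splitting with a loser in $H$ lowers the total weight by at least $e^{-t}/10$, so there are at most $10n$ of these. In any other splitting the new edge has weight at least $e^{-t}(e^{-1}-2/10)$, so it stays in $H$, and the splitting is an exchange along $H$. Apply Lemma \ref{exch} to each run of exchanges. The weights on $H$ lie between $e^{-t}/10$ and $e^{-t}$, which bounds the change of $\Phi$.

(b) Splittings in different components commute. On a circle component they are exchanges, and Lemma \ref{exch} and (\ref{gap}) apply. The main step consists of all the splittings in the union $H$ of the other components.

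A deep spiral meeting a component $W$ of $H$ contains a heavy edge. By (\ref{gap}) all its edges are heavy. Since $W$ is not a circle, a heavy edge is attached to the spiral, so its depth is at most $e^K$.

Let $v$ be the measure of Lemma \ref{rec} at time $t+T$, restricted to $H$. On $\tau_t$ it gives an integer measure $\xi$ supported on $H$, with $\xi\le Ce^{t+T+K}x\le Ce^{T+K}$. There are at most $C$ choices for $H$ and for the weights $v$. By Proposition \ref{dim}, there are at most $(Ce^{T+K})^{\delta-r}$ choices for $\xi$. The main step is directed by $\xi$, splits only labels of $H$, and ends with the weights $v$.

Take two sequences with these three properties. Their common continuation also has the weights $v$. The additional splittings therefore have losers of $\xi$-weight zero, so they are exchanges along $H$. By Lemma \ref{exch} there are at most $C$ of them. The two results thus differ by a bounded number of splittings and inverse splittings. Hence $(\xi,v)$ leaves at most $C$ possible results. $\square$

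\subsection{The upper bounds.}

Up to conjugacy there are at most $C$ choices for $\tau_0^*$. Since $\tau_R^*=f(\tau_0^*)$ and a track has at most $C$ symmetries, it suffices to count the possible tracks $\tau_R^*$. We decompose the good windows by Lemma \ref{window}(b). We cut the bad windows into intervals of length at most 1 and decompose these by (a). Twist moves need not be recorded, as they do not change $\tau^*$.

Let $\tau\to\tau'$ be any other step. Put $M=e^K$ for a main step and $M=3$ for a single splitting. Call a spiral of $\tau$ {\em persistent} if its depth exceeds $M$. It remains a deep spiral of $\tau'$, and its depth drops by at most one. Indeed, a main step does not touch it, and a splitting on it is an exchange which lowers its minimal weight by at most $w(c)$. Call the other deep spirals of $\tau'$ {\em new}. We record:\\
$\bullet$ which circles of $\tau^*$ are deep spirals of $\tau$, which of these are persistent, and the depths of the others;\\
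$\bullet$ the result of the step, the drops in depth, and which circles are new spirals;\\
$\bullet$ the depths of the new spirals.

These data determine $(\tau')^*$ from $\tau^*$. To see this, let $D$ be the product of the $D_c^{m(c)}$ over the persistent spirals. The first item gives $D\tau$. The step, performed on $D\tau$, gives $D\tau'$. The new spirals are disjoint from the persistent ones, so they are circles of $D\tau'$, and the remaining data give $(\tau')^*$.

The choice of $K$, of the number and types of the windows, and of the number $r$ in each good window costs a factor at most $e^{C\epsilon\log L+O_\epsilon(1)}$. Fix these choices and put $\rho=T\sum r$, the sum being over the good windows.

Apart from the result of the step, the first two items offer at most $CM^n$ choices. There are at most $R/T$ good windows, and $K=\epsilon T$. By Lemma \ref{window} and (\ref{bad}), the first two items offer in total at most
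\[
\exp\big((\delta+C\epsilon)\log L-\rho+O_\epsilon(1)\big)
\]
choices.

For the third item we use $\Phi(\tau_R)=\Phi(\tau_0)$. In each recorded step,
\[
\Phi(\tau')-\Phi(\tau)\ge\sum_{c\ \rm new}\log m(c)-n\log(2M).
\]
Lemma \ref{window} bounds the decrease of $\Phi$ in the twist moves. Summing over one period, the product of all the new depths is at most
\[
X=\exp\big(\rho+C\epsilon\log L+O_\epsilon(1)\big).
\]
Their number is $p\le C\epsilon\log L+O_\epsilon(1)$. The $p$-tuples of positive integers with product at most $X$ number at most $X^{1+\epsilon}\zeta(1+\epsilon)^p$, and $\zeta(1+\epsilon)\le2/\epsilon$.

Multiplying, and using $\rho\le n\log L$, we find at most $C_\epsilon L^{\delta+C\epsilon\log(1/\epsilon)}$ conjugacy classes. As $\epsilon$ is arbitrarily small, this proves the upper bound in Theorem \ref{main}, and Theorem \ref{strata}(i). $\square$

\section{Construction of examples.}

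We follow the idea of [Lo], with the powers of one twist replaced by many mapping classes supported on displaced subsurfaces. Sub-tracks are used in a similar spirit in [Ha1]. In this section $S$ may be punctured, complementary regions may be once-punctured discs, and constants depend on the fixed data. We write $\tau'\prec\tau$ when $\tau'$ is carried by $\tau$ through a train-track morphism.

\subsection{A general construction.}

Let $W$ be a connected track. A positive measure (the {\em heights}) and positive {\em widths} make its neighbourhood a union of rectangles. Suppose that every boundary component has a cusp. Suppose also that there are numbers $\ell(\kappa)>0$ such that each side, between cusps $\kappa$ and $\kappa'$, has length $\ell(\kappa)+\ell(\kappa')$. Each side then has a {\em base point}, at distance $\ell(\kappa)$ from $\kappa$. Zipping up from the cusps to the base points gives a closed flat surface $q_W$. It has one marked point for each boundary component, and one horizontal {\em prong} of length $\ell(\kappa)$ for each cusp.

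A sub-track $W\subset\tau$ with such a structure is a {\em piece} if every other half-edge of $\tau$ attached to $W$ either enters a cusp, or joins a side while pointing away from the base point of that side. We write $d(W)=\dim V(W)$. We write $Y(W)$ for the neighbourhood of $W$ together with the complementary regions that $W$ shares with $\tau$.

We use the Masur-Veech theorem [Ma], [Ve]. The flow $a_t={\rm diag}(e^t,e^{-t})$ preserves a finite measure $\mu$ on the unit area locus of a stratum, induced by Lebesgue measure in period coordinates, and it is ergodic on each component. This remains true when horizontal prongs are marked. The proof below is a form of the recurrence argument of Margulis [Mar].

\begin{lemma}\label{loops}
Let $W$ be a piece. For large $L$ there are at least $L^{d(W)}/C$ mapping classes $\gamma$ supported in $Y(W)$, acting differently on $V(W)$, with $\gamma(\tau)\prec\tau$. The morphism sends $W$ into $W$ and changes the other edges only by prolonging them in $W$. All edges have images of length at most $L$.

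There is also one such class $\varphi_W$ for which the image of each edge of $W$, and each prolongation, covers all of $W$.
\end{lemma}

{\em Proof.} Mark all the prongs and normalise the area of $q_W$. Its stratum has dimension $d=d(W)$. On a small neighbourhood $B$ of $q_W$, slitting the prongs to the lengths $\ell(\kappa)$ gives rectangles assembled according to $W$. Their heights are linear coordinates for the vertical periods.

Let $t$ be large and $q\in B\cap a_tB$. Slitting $q$ further, to the lengths $e^t\ell(\kappa)$, gives a second copy of $W$. It is carried by the first, and its widths are comparable to $e^t$. Prolong each attached half-edge along its prong, and attach it $e^t$ times farther from the marked point. This is possible because it points away from that point. The result is $\gamma(\tau)$ for some $\gamma$ supported in $Y(W)$. Sliding vertices to the nearest singular ties gives a morphism as in the statement, with lengths at most $Ce^t$.

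The heights of $q$ lie in the image under $\gamma$ of a ball of radius $Ce^{-t}$ in $V(W)$, and $\gamma$ preserves volume. So the points $q$ giving the same action on $V(W)$ have measure at most $Ce^{-dt}$. By Khintchine's recurrence theorem, $\mu(B\cap a_tB)\ge\mu(B)^2/2$ for a set of times $t$ with bounded gaps. This gives the count.

For $\varphi_W$, take a point of $B$ with minimal horizontal foliation that lies in $a_tB$ for arbitrarily large $t$. $\square$\\

Now let $\tau$ be a filling track. Take disjoint pieces $W_1,\dots,W_k$ and spirals $c_1,\dots,c_r$ which together contain all its vertices. For the twist $D_{c_j}^2$ we use the morphism that prolongs each half-edge attached to $c_j$ by one turn. Let $\varphi$ be the product of the $\varphi_{W_i}$ and the $D_{c_j}^2$, and put $d=r+\sum d(W_i)$.

\begin{proposition}\label{many}
Let $\sigma$ be a mapping class with $\sigma(\tau)\prec\tau$. Assume that:\\
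(a) the incidence matrix of $\sigma\varphi$ is primitive;\\
(b) the curves contained in the subsurfaces $Y(W_i)$ and $\sigma Y(W_i)$ fill $S$.\\
Consider the mapping classes
\[
f=\sigma\,\varphi^2\,\gamma_1\cdots\gamma_k\,D_{c_1}^{2n_1}\cdots D_{c_r}^{2n_r}\,\varphi^2 ,
\]
with $\gamma_i$ given by Lemma \ref{loops} for $W_i$, and $0\le n_j\le L$. They are pseudo-Anosov, with the singularity type of $\tau$ and dilatation at most $CL$. They form at least $L^d/(\log L)^C$ conjugacy classes.
\end{proposition}

{\em Proof.} We use the Casson-Bleiler criterion in the form [Lo, Proposition 2.2]. If the incidence matrix is primitive and the invariant foliation has the singularity type of $\tau$, then $f$ is pseudo-Anosov. The two positive eigenvectors then give the heights and widths of a Markov partition modelled on $\tau$; see also [BH].

The matrix of $f$ is primitive by (a). Its entries are at most $CL$, because the middle factors act on disjoint sub-tracks. The map $\varphi$ pushes every cusp forward. So $f^j(\tau)$ is obtained from $\tau$ by cutting along initial segments of all the separatrices, with lengths tending to infinity. These tracks all have the same complementary regions and positive weights. Hence no separatrix ends at a cusp, and the criterion applies.

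There are at least $L^d/C$ distinct maps $f$. It remains to bound how many of them can be conjugate. Normalise the largest height and the largest width on $\tau$ to be 1. By primitivity, all of them are at least $L^{-C}$. Let $X_f(t)$ be the Teichm\"uller axis of $f$, with this flat surface at $t=0$.

The tracks $\varphi^{-1}(\tau)$ and $\sigma\varphi(\tau)$ lie between $f^{-1}(\tau)$ and $f(\tau)$, so they also inherit rectangle decompositions. Each of them is preceded and followed by a factor $\varphi$. By the positivity of $\varphi_{W_i}$, the heights on $\varphi^{-1}(W_i)$ agree up to a factor $C$, and so do the widths. The same holds on $\sigma\varphi(W_i)$. For each of these sub-tracks there is therefore a time $|t|\le C\log L$ at which its rectangles form, up to scale, a surface $C$-bilipschitz to a fixed one.

By (b), fix a finite filling set $\mathcal C$ of curves, each lying in some $Y(W_i)$ or $\sigma Y(W_i)$. Each curve of $\mathcal C$ has extremal length at most $C$ on some $X_f(t)$ with $|t|\le C\log L$.

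Suppose that $f'=\psi^{-1}f\psi$ is also in the family. Composing $\psi$ with a power of $f$, we may assume that it sends $X_{f'}(0)$ to a point of the axis of $f$ within $\log(CL)$ of $X_f(0)$. Each curve of $\psi(\mathcal C)$ then has extremal length at most $C$ on $X_f(t)$, for some integer $|t|\le C\log L$. A Riemann surface has boundedly many simple curves of extremal length at most $C$, since their intersection numbers are bounded. As $\mathcal C$ fills, there are at most $(\log L)^C$ choices for $\psi$. $\square$\\

In the examples it is convenient to describe tracks with vertices of higher valency. They are made trivalent by zipping slightly at the cusps, which preserves the property of being a piece.

\subsection{A ring of tori.}

Let $m=g-1\ge8$. Start with a flat torus with two marked points and minimal vertical foliation, of one of two kinds:\\
(I) a quadratic differential with two simple zeros, and simple poles at the marked points;\\
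(II) a translation torus.\\
Slit it along generic initial segments of the horizontal prongs and collapse the vertical segments. This gives a track $Z$. The marked points lie in monogons in case (I). In case (II) they lie in bigons, and $Z$ is oriented.

Remove discs around the marked points and glue $m$ copies cyclically, along curves $c_j$, $j\in\mathbb Z/m$. The surface $S$ has genus $g$. Connect consecutive copies of $Z$ as follows, in the same way for all $j$.

$\bullet$ In case (I), add $c_j$ to the track. Join it by an edge to the cusp of each adjacent monogon, so that it becomes a spiral. This creates two triangles.

$\bullet$ In case (II), join the cusps of the two adjacent bigons by two disjoint edges crossing $c_j$ in opposite directions, compatibly with the orientation. This creates two quadrilaterals.

The resulting track $\tau$ is invariant under the rotations of the ring. It is maximal in case (I). In case (II) it is oriented and has the type of $\mathcal H(1,\dots,1)$.

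A chain $W$ of $a<m$ consecutive copies of $Z$, with the connections between them, is a piece. Indeed:

$\bullet$ It has a positive measure. In case (I) the switch conditions of $Z$ are independent, so $Z$ absorbs any small weights on the connecting edges. In case (II) we give both edges of a connection the same small weight.

$\bullet$ The numbers $\ell(\kappa)$ exist. A new triangle requires the strict triangle inequalities, which hold if $c_j$ is short and the connecting edge is long. A new quadrilateral requires equal sums of opposite sides, which we arrange with the widths of its two connecting edges.

$\bullet$ The outer edges enter cusps of $W$.

An Euler characteristic count gives $d(W)=6a-2$ in case (I), and $d(W)=4a-1$ in case (II).

Let $\sigma$ be the rotation by $s=\lfloor m/2\rfloor$ steps. Since $m\ge8$, we can write $m=a_1+a_2+a_3$ with $1\le a_i<s$. Cut the ring along three of the curves $c_j$ into subsurfaces $Y_1,Y_2,Y_3$ made of $a_1,a_2,a_3$ tori. Take the corresponding chains as the pieces $W_i$. In case (I), take the three cutting curves as the spirals. Then
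\[
d=(6m-6)+3=6g-9\ \mbox{ in case (I)},\qquad d=4m-3=4g-7\ \mbox{ in case (II)}.
\]

We have $a_i<s\le m-s$. So $\sigma(Y_i)$ is disjoint from $Y_i$ and contains a torus of each of the other two subsurfaces. Moreover $\sigma^{\pm1}$ sends each cutting curve into the interior of some $Y_i$. This gives (b).

Under $\sigma\varphi$, an edge of $W_i$, or an edge attached to $W_i$, covers $\sigma(W_i)$. An edge of a cutting curve is sent into some $W_i$. So every edge eventually covers all three $\sigma(W_i)$ at once. Their union contains the connections at the three cuts, and the images of these connections cover the rest of $\tau$. This gives (a).

Each map of Proposition \ref{many} is represented by $\sigma$ composed with a homeomorphism that preserves each $Y_i$. This representative has no fixed point. Every fixed point of a pseudo-Anosov homeomorphism of a closed surface is an essential Nielsen class [BK]. So the pseudo-Anosov representative has no fixed point either.

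Case (I) gives $P_g(L,0)\ge L^{6g-9}/(\log L)^C$ for large $L$, which completes the proof of Theorem \ref{main}. In case (II) the maps preserve the orientation of $\tau$, and we obtain Theorem \ref{strata}(iii). $\square$

\subsection{The hyperelliptic components.}

Let $g\ge6$. We work in the plane with $2g+1$ punctures. Consider a planar tree whose vertices are the punctures, with the edges at each vertex listed counterclockwise from a chosen first one. It defines a train-track: at each vertex the edges become tangent, in the given order, and continue into a small loop around the puncture. The weights of the edges of the tree are coordinates on $V$. For a tree with $a$ vertices, the outer region has $a-2$ cusps.

Take three stars $A,B,E$ with centres $u,v,z$ and with $g-3$, $g-4$ and $2$ leaves. Take three more vertices $w,w',p$. Place $u,w,p,v$ from left to right on a horizontal line, with $w'$ below it and $z$ above it. Add the edges
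\[
b_1=uw,\quad b_2=ww',\quad b_3=wp,\quad b_4=zp,\quad b_5=pv .
\]
The order is $(b_1,b_2,b_3)$ at $w$ and $(b_4,b_3,b_5)$ at $p$. At $u$, $v$ and $z$, the added edge is neither first nor last. This defines $\tau$.

A second tree defines a track $\tau'\prec\tau$. Keep all the edges except $b_4$ and $b_5$, and replace these two by
\[
b_5'=b_1b_3b_5\ \mbox{ (from $u$ to $v$)},\qquad b_4'=b_4b_5\ \mbox{ (from $z$ to $v$)}.
\]
The edge $b_5'$ runs just above the horizontal line, following the loops at $w$ and $p$. The edge $b_4'$ follows $b_4$ and then runs just above $b_5'$. Put
\[
\begin{array}{lll}
W_1=A\cup b_1\cup b_2,& W_2=E,& W_3=B\cup b_5\qquad\mbox{in }\tau,\\[2pt]
W_1'=B\cup b_4'\cup E,& W_2'=b_2\cup b_3,& W_3'=A\qquad\mbox{in }\tau' .
\end{array}
\]
In both rows the sub-trees have $g$, $3$ and $g-2$ vertices. In $\tau$, the edges $b_4,b_3$ join $W_3$ to $W_2,W_1$. In $\tau'$, the edges $b_1,b_5'$ join $W_3'$ to $W_2',W_1'$. In both cases these two edges leave the third sub-tree side by side, in this counterclockwise order.

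All six sub-tracks are pieces. Give the loops very small widths. Take $\ell=1$ at all the outer cusps, except for three cusps where $\ell=3$: the cusp of $W_1$ above $b_1$ at $u$, the cusp of $W_3$ above $b_5$ at $v$, and the outer cusp of $W_2'$. The only edges that do not end at a leaf are $b_1$ in $W_1$ and $b_4'$ in $W_1'$. Give them width 2. Every side that passes around a leaf can be adjusted with the widths of its leaf edges. In $W_2'$ we take widths close to 2 for $b_2$ and close to 1 for $b_3$.

The attached edges enter cusps, except in the following three cases. In each case the edge points away from the cusp from which the distances are measured.\\
$\bullet$ In $W_1$, measuring from the cusp at $w$ along $b_2$, the base point is at distance 1, and $b_3$ is attached near distance 2.\\
$\bullet$ In $W_3$, measuring from $v$ along the lower side of $b_5$, the base point is at distance 1, and $b_3,b_4$ are attached near distance 2.\\
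$\bullet$ In $W_2'$, measuring from the cusp along $b_2$, the base point is at distance 3, and $b_1$ is attached near distance 4.

In each of the six pieces, the attached edges lie along a single prong, which we mark. The flat spheres $q_{W_i}$ and $q_{W_i'}$ belong to the same stratum, with unlabelled poles at the punctures. This stratum is connected, and remains so with the marked prong, because rotating the differential permutes the prongs cyclically.

By ergodicity, the argument of Lemma \ref{loops} slits $W_i'$ into a copy of $W_i$, with the marked prongs matched. Prolong the two connecting edges along these prongs and attach them as in $\tau$. We obtain a planar copy of $\tau$, that is, a braid $\sigma$ with
\[
\sigma(\tau)\prec\tau'\prec\tau,\qquad \sigma(W_i)\prec W_i' .
\]
It sends $b_3$ and $b_4$ to prolongations of $b_5'$ and $b_1$.

We check the hypotheses of Proposition \ref{many}. Under $\sigma\varphi$:\\
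$\bullet$ an edge of $W_3$ covers $A\subset W_1$;\\
$\bullet$ an edge of $W_1$ covers $W_3\cup b_4\cup W_2$;\\
$\bullet$ the edge $b_4$, and each edge of $W_2$, covers $b_2\cup b_3$;\\
$\bullet$ the edge $b_3$ covers all of $\tau$ except $b_2$ and its loop at $w'$.\\
So (a) holds. Each edge of the spanning tree $A\cup B\cup E\cup b_1\cup b_2\cup b_3\cup b_4'\cup b_5$ lies in one of the six pieces. The curves surrounding these edges fill, so (b) holds. Finally
\[
d=(g-1)+2+(g-3)=2g-2 .
\]

Let $f$ be one of the resulting pseudo-Anosov braids. We compute its trace on $V(\tau)$, in the coordinates given by the edges of the tree. The image of $W_i'$ in $\tau$ contains no tree edge of $W_i$, so these edges contribute nothing. The image of $b_4$ follows $b_1$, $W_2'$ and $W_3'$, so it avoids $b_4$. The image of $b_3$ follows $b_5'$ once, and otherwise $W_1'$ and $W_3'$, so it crosses $b_3$ exactly once. The trace is therefore 1.

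Take the double cover branched at the punctures and at infinity. It is the orientation cover of $\tau$, and it has genus $g$. Let $\hat f$ be the lift of $f$ that preserves the orientation of the foliations. It belongs to $\mathcal H^{hyp}(2g-2)$. Lifting weights to oriented cycles identifies $V(\tau)$ equivariantly with the first homology of the cover. So the Lefschetz number of $\hat f$ is $2-1=1$. The zero has index at most 1, and every other fixed point has index $-1$. Hence the zero has index 1 and is the only fixed point.

A conjugacy between two such lifts respects their hyperelliptic involutions, so it descends to the sphere. We obtain at least $L^{2g-2}/(\log L)^C$ conjugacy classes without fixed points of negative index. With Theorem \ref{strata}(i), this proves Theorem \ref{strata}(ii). $\square$\\

{\em Remark.} The exact exponent is not determined here for the other Abelian components. For $\mathcal H(1,\dots,1)$ with $g\ge9$, our bounds are $h-4$ and $h-2$. The argument of section 4 uses only a bound on $\dim U$. So any improvement of Proposition \ref{dim} for a particular component improves the counting in that component by the same amount.

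\bigskip

{\Large{\bf References}}

[Ag] I.Agol. {\em Ideal triangulations of pseudo-Anosov mapping tori.} Contemp. Math. 560 (2011), 1-17.

[AHT] I.Agol, J.Hass, W.Thurston. {\em The computational complexity of knot genus and spanning area.} Trans. A.M.S. 358 (2006), 3821-3850.

[AFT] T.Aougab, D.Futer, S.Taylor. {\em On fixed points of pseudo-Anosov maps.} arXiv:2509.07818.

[BH] M.Bestvina, M.Handel. {\em Train-tracks for surface homeomorphisms.} Topology 34 (1995), 109-140.

[BK] J.Birman, M.Kidwell. {\em Fixed points of pseudo-Anosov diffeomorphisms of surfaces.} Adv. Math. 46 (1982), 217-220.

[BL] C.Boissy, E.Lanneau. {\em Geodesic length spectrum of hyperelliptic connected components.} arXiv:1705.10379.

[Bu] A.Bufetov. {\em Logarithmic asymptotics for the number of periodic orbits of the Teichm\"uller flow on Veech's space of zippered rectangles.} Moscow Math. J. 9 (2009), 245-261.

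[EM] A.Eskin, M.Mirzakhani. {\em Counting closed geodesics in moduli space.} J. Mod. Dyn. 5 (2011), 71-105.

[EMR] A.Eskin, M.Mirzakhani, K.Rafi. {\em Counting closed geodesics in strata.} Invent. Math. 215 (2019), 535-607.

[Ha1] U.Hamenst\"adt. {\em Periodic orbits in the thin part of strata.} arXiv:2312.11656.

[Ha2] U.Hamenst\"adt. {\em Symbolic dynamics for the Teichm\"uller flow.} arXiv:1112.6107.

[Lo] J.Los. {\em Infinite sequence of fixed point free pseudo-Anosov homeomorphisms.} arXiv:0806.4027.

[Mar] G.Margulis. {\em On some aspects of the theory of Anosov systems.} Springer (2004).

[MMY] S.Marmi, P.Moussa, J.-C.Yoccoz. {\em The cohomological equation for Roth-type interval exchange maps.} J. A.M.S. 18 (2005), 823-872.

[Ma] H.Masur. {\em Interval exchange transformations and measured foliations.} Annals of Math. 115 (1982), 169-200.

[PH] R.C.Penner with J.L.Harer. {\em Combinatorics of train tracks.} Annals of Math. Studies 125 (1992).

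[Ve] W.A.Veech. {\em The Teichm\"uller geodesic flow.} Annals of Math. 124 (1986), 441-530.

\end{document}
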